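\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\Arf}{Arf}

\begin{document}
\title[Crystalline Discriminants and Determinants]{Crystalline Discriminants and Determinants of Cohomology over Perfect Fields}
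\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective variety of dimension $2m$ over a perfect field of characteristic $p>0$. We prove Ogus's conjecture that the crystalline discriminant of $X$ is a sign determined by the Betti numbers. The proof works for every $p$, including $2$, and needs no lifting of $X$. We deduce the characteristic $2$ counterpart of T.~Saito's determinant theorem: the determinant of $H^{2m}(X_{\bar k},\Q_\ell(m))$ is the Artin--Schreier character given by the Arf invariant of the cup product on crystalline cohomology.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, which may be $2$, and a perfect field $k$ of characteristic $p$. Write $\bar k$ for an algebraic closure, $G_k$ for the absolute Galois group, $K(k)$ for the fraction field of the Witt ring $W(k)$, and $\sigma$ for its Frobenius. Let $X$ be a smooth, projective, geometrically connected $k$-scheme of even dimension $n=2m$, with Betti numbers $b_i$, and put
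$$\beta(X)\coloneqq m\,b_n+\sum_{i<n}b_i .$$
For a complex variety, Poincar\'e duality and the Hodge--Riemann relations show that the cup product on $H^n(X,\Z)/\mathrm{torsion}$ has determinant $(-1)^{\beta(X)}$. In characteristic $p$ there is no such lattice. Ogus introduced the following substitute for its determinant in \cite{Ogu82}.

\begin{definition}
\label{def:crisdisc}
Let $V=H^n_{\cris}(X_{\bar k}/W(\bar k))[1/p]$, and let $\varphi$ be the crystalline Frobenius divided by $p^m$. Choose a basis $(v_i)$ of $V$ whose exterior product is fixed by $\varphi$. The \emph{crystalline discriminant} of $X$ is
$$d_p(X)\coloneqq\det\Bigl(\int_X v_i v_j\Bigr)\ \in\ \Q_p^\times/\Q_p^{\times 2}.$$
\end{definition}

Ogus conjectured, for odd $p$, that $d_p(X)$ is given by the same sign as in the complex case. The question is closely tied to the quadratic character
$$\varepsilon_X\coloneqq\det H^n_{\text{\'et}}(X_{\bar k},\Q_\ell(m))\colon G_k\to\{\pm1\}\qquad(\ell\ne p),$$
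which makes sense over any field and was computed by T.~Saito away from characteristic $2$.

\begin{theorem}[\cite{Sai94}]
\label{thm:saito}
Let $X$ be as above, but over any field of characteristic different from $2$. Let $\chi$ be its Euler characteristic and let $b^-=\sum_{i<n}\dim H^i_{\mathrm{dR}}(X)$. Then $\varepsilon_X$ is the Kummer character of $(-1)^{m\chi+b^-}$ times the determinant of the cup product on $H^n_{\mathrm{dR}}(X)$.
\end{theorem}

This leaves two problems. The theorem says nothing in characteristic $2$. For odd $p$ it cannot detect $d_p(X)$ once $k$ contains $\F_{p^2}$, since every element of $\F_p$ is then a square in $k$. We settle both problems for projective varieties.

\begin{theorem}
\label{thm:ogus}
For every prime $p$ we have $d_p(X)=(-1)^{\beta(X)}$ in $\Q_p^\times/\Q_p^{\times2}$.
\end{theorem}

\begin{theorem}
\label{thm:arf}
Let $p=2$. Let $\Lambda=H^n_{\cris}(X/W(k))/\mathrm{torsion}$, and let $\det\Lambda$ be the determinant of the cup product in any basis of $\Lambda$.
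\begin{enumerate}
\item We can write $(-1)^{\beta(X)}\det\Lambda=u^2(1+4c)$ with $u\in W(k)^\times$ and $c\in W(k)$.
\item For any such $u$ and $c$, the character $\varepsilon_X$ is the Artin--Schreier character of the equation $z^2+z=\bar c$, where $\bar c\in k$ is the residue of $c$.
\item If $\Lambda$ is even, then the class of $\bar c$ in $k/\{a^2+a\}$ is the Arf invariant of the quadratic form $\frac12\int_Xx^2 \bmod 2$ on $\Lambda/2\Lambda$.
\end{enumerate}
\end{theorem}

In view of (3) we call the class of $\bar c$ the \emph{Arf invariant} $\Arf(\Lambda)$, whether or not $\Lambda$ is even. Passing to a perfect closure does not change $\varepsilon_X$, so Theorem~\ref{thm:arf} computes this character over every field of characteristic $2$.

The main work lies in Theorem~\ref{thm:ogus} over $\Fbar$. There we show that the $\ell$-adic discriminants and the crystalline discriminant are all the classes of a single rational number of sign $(-1)^{\beta(X)}$. Poincar\'e duality then forces this number to be $\pm1$ up to squares. Such a rational number is easy to find on the part of the cohomology where the normalized Frobenius $F$ has no eigenvalue $\pm1$: it is $\det(F-F^{-1})$. The obstacle is the remaining part, which is not known to be spanned by algebraic classes.

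We avoid the Tate conjecture by moving the problem into a family. Let $Z$ be a hypersurface section of large even degree of an odd-dimensional variety $Y$, such as $X\times\PP^1$. Degenerating $Z$ to two sections of half the degree computes its discriminant, because the two halves contribute equally. On the other hand, big monodromy lets us choose $Z$ so that $F$ has no eigenvalue $\pm1$ on the vanishing cohomology. Comparing the two computations gives the discriminant of the cohomology that $Z$ inherits from $Y$.

When $X$ lifts to characteristic $0$, Theorem~\ref{thm:ogus} follows from the crystalline comparison theorem, so its content lies in the varieties that do not lift. Results of the form of Theorem~\ref{thm:arf} go back to Berlekamp \cite{Ber76} and Berg\'e--Martinet \cite{BM85} in dimension $0$. They were obtained for hypersurfaces by Saito \cite{Sai12} and for complete intersections by Terakado \cite{Ter18}, and Takeuchi \cite{Tak} proved a local version for isolated singularities. These works describe the character through a discriminant of lifted equations. For related results on determinants and discriminants in $\ell$-adic cohomology see Suh \cite{Suh12}, Elsenhans--Jahnel \cite{EJ15}, and Ancona--Marmora \cite{AM}; the last paper also treats the $p$-adic form for liftable motives. We need the $\ell$-adic discriminants in order to compute the crystalline one, and we claim no novelty for them.

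Several of our tools are borrowed. The degeneration is the one behind the extended double point relation of Levine--Pandharipande \cite{LP09}, and Proposition~\ref{prop:additive} is modelled on Novikov's additivity of the signature. The formula $\det(F-F^{-1})$ for a discriminant is classical, and formulas of this kind are applied to Frobenius in \cite{EJ15}. The monodromy theorem is due to Deligne and Katz. Projectivity is essential to our argument, and we do not treat proper non-projective varieties.

\section{Preliminary Results on Discriminants and Cohomology in Families}

\subsection{Conventions on Cohomology}

\begin{convention}
A \emph{variety} is a smooth, projective, geometrically connected scheme over a field. From now on $\ell$ denotes any prime, and $\ell=p$ is allowed. For a projective scheme $T$ over an algebraically closed field $\kappa$ of characteristic $p$, we write $H^i_\ell(T)$ for \'etale cohomology with coefficients in $\Q_\ell$ if $\ell\neq p$, and for rigid cohomology over $K(\kappa)$ if $\ell=p$. In the second case there is a $\sigma$-linear Frobenius $\varphi$, and the twist $(m)$ divides it by $p^m$. Line bundles and divisors are identified with their classes in $H^2_\ell(T)(1)$.
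\end{convention}

Embed $T$ in a projective space. Restricting functions from the tube of $T$ to its completed divided power envelope gives a map of differential graded algebras, and hence a functorial, Frobenius-equivariant ring homomorphism
\begin{equation}
\label{eq:rigcris}
H^*_p(T)\to H^*_{\cris}(T/W(\kappa))[1/p].
\end{equation}
It is an isomorphism when $T$ is smooth \cite[\S1]{Ber97}.

On varieties each $H^*_\ell$ is a Weil cohomology. For a variety of dimension $n$, the cup product is perfect on integral $H^n$ modulo torsion; see \cite{Ber74} for $\ell=p$. Over $\Fbar$, the weak and hard Lefschetz theorems hold for every $\ell$. If the variety is defined over $\F_q$, then the geometric Frobenius $F$ acts linearly on $H^i_\ell$, and it commutes with $\varphi$ when $\ell=p$. Its characteristic polynomial lies in $\Z[t]$, is independent of $\ell$, and has roots of absolute value $q^{i/2}$. These facts are proved in \cite{Del74,Del80,KM74}.

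\subsection{Orthogonal Spaces and their Discriminants}

\begin{definition}
For $\ell\neq p$, an \emph{$\ell$-orthogonal space} is a finite-dimensional $\Q_\ell$-vector space $V$ with a nondegenerate symmetric bilinear form $b$. Its \emph{discriminant} $\disc V\in\Q_\ell^\times/\Q_\ell^{\times2}$ is the Gram determinant of any basis.

A \emph{$p$-orthogonal space} over a perfect field $\kappa$ is a finite-dimensional $K(\kappa)$-vector space $V$ with such a form and with a $\sigma$-linear bijection $\varphi$ satisfying $b(\varphi x,\varphi y)=\sigma(b(x,y))$. Its \emph{discriminant} $\disc V\in\Q_p^\times/\Q_p^{\times2}$ is the Gram determinant of any basis of $V\otimes K(\bar\kappa)$ whose exterior product is fixed by $\varphi$.
\end{definition}

The second definition makes sense because the square of $\det V$ is the unit isocrystal. Thus $\det V$ has slope $0$, and the $\varphi$-fixed vectors of $\det V\otimes K(\bar\kappa)$ form a $\Q_p$-line on which the induced form takes values in $\Q_p$. The group $G_\kappa$ acts on this line through a character
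$$\varepsilon(V)\colon G_\kappa\to\{\pm1\}.$$
When $\ell=p$, all subspaces and maps below are understood to be compatible with $\varphi$.

\begin{lemma}
\label{lem:linear}
Let $V$ be an $\ell$-orthogonal space.
\begin{enumerate}
\item The discriminant is multiplicative in orthogonal sums. Scaling the form by $c\in\Q^\times$ multiplies $\disc V$ by $c^{\dim V}$.
\item If $I\subset V$ is totally isotropic, then $\disc V=(-1)^{\dim I}\disc(I^\perp/I)$.
\item If $F$ is a linear isometry of $V$ with no eigenvalue $\pm1$, then $\disc V=\det(F-F^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\ell=p$ we may take $\kappa$ algebraically closed. Part (1) is immediate.

For (2), choose a basis $(x_i)$ of $I$, vectors $(z_j)$ in $I^\perp$ lifting a basis of $I^\perp/I$, and vectors $(y_i)$ with $b(x_i,y_{i'})$ equal to $1$ for $i=i'$ and to $0$ otherwise. The Gram determinant of $(x,z,y)$ is $(-1)^{\dim I}$ times that of $(z)$. The exterior product of $(x,z,y)$ depends only on the exterior product of $(z)$ in $\det(I^\perp/I)$. If $\ell=p$, then $\varphi$ carries $(x,z,y)$ to another system of the same kind. So the first exterior product is fixed by $\varphi$ whenever the second one is.

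For (3), the operator $S=F-F^{-1}$ is invertible and skew-adjoint, so $\omega(x,y)=b(Sx,y)$ is a nondegenerate alternating form. In a symplectic basis for $\omega$, the Gram determinant of $b$ is $(\det S)^{-1}$. If $\ell=p$, then $\varphi$ commutes with $S$ and carries symplectic bases to symplectic bases. All symplectic bases have the same exterior product, so this product is fixed by $\varphi$.
\end{proof}

\subsection{Lefschetz Forms}

It is convenient to work in every even degree up to the dimension.

\begin{definition}
Let $X$ be a variety of dimension $N$ over an algebraically closed field of characteristic $p$, let $L$ be ample, and let $n=2m\le N$. The \emph{Lefschetz form} on $H^n_\ell(X)(m)$ is $(x,y)\mapsto\int_X xyL^{N-n}$. Using this form, put
$$\beta_n(X)\coloneqq m\,b_n(X)+\sum_{i<n}b_i(X),\qquad
\delta^n_\ell(X,L)\coloneqq(-1)^{\beta_n(X)}\disc H^n_\ell(X)(m).$$
For $n=N$ we write simply $\beta(X)$ and $\delta_\ell(X)$.
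\end{definition}

The form is nondegenerate over $\Fbar$ by hard Lefschetz, and in general by Corollary~\ref{cor:constant} below. We also allow a finite reduced scheme in place of $X$; then $\beta=0$ and $\delta_\ell=1$. Theorem~\ref{thm:ogus} asserts that $\delta_p(X_{\bar k})=1$.

If $X$ has dimension $n=2m$ and Euler characteristic $\chi(X)$, then Poincar\'e duality gives
\begin{equation}
\label{eq:beta}
b_n(X)\equiv\chi(X),\qquad \beta(X)\equiv m\chi(X)+\tfrac12\bigl(\chi(X)-b_n(X)\bigr)\pmod 2 .
\end{equation}
In odd dimension the Euler characteristic is even, since the middle pairing is alternating.

\begin{lemma}
\label{lem:blowup}
Let $B$ be a variety over $\Fbar$ of dimension $n=2m\geq 2$. Let $B'$ be its blow-up along a smooth subscheme $E$ of codimension $2$, assumed connected if $n>2$. Then $\chi(B')=\chi(B)+\chi(E)$ and $\delta_\ell(B')=\delta_\ell(B)\,\delta_\ell(E)$.
\end{lemma}

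\begin{proof}
We have $H^i_\ell(B')=H^i_\ell(B)\oplus H^{i-2}_\ell(E)(-1)$. For $i=n$ the sum is orthogonal, and the form on the second summand is minus the cup product of $E$. So the discriminant of $B'$ is $(-1)^{\chi(E)}$ times the product of those of $B$ and $E$. By \eqref{eq:beta} we also have $\beta(B')\equiv\beta(B)+\beta(E)+\chi(E)\pmod 2$.
\end{proof}

\subsection{Base Change of the Discriminant}

Let $S$ be a smooth connected affine scheme over $\F_p$ or $\Fbar$. Let $R$ be a $p$-adically complete, $p$-torsion free lift of its coordinate ring, with a Frobenius lift $\sigma$. Then $R$ is a regular domain in which $p$ is a prime element. A point $s$ of $S$ with values in a perfect field $\kappa$ lifts uniquely to a $\sigma$-equivariant map $R\to W(\kappa)$. We write $\cV_s$ for the base change of an $R[1/p]$-module $\cV$ along this map.

\begin{lemma}
\label{lem:family}
Let $\cV$ be a finite projective $R[1/p]$-module with free determinant. Suppose that $\cV$ has a perfect symmetric form $b$ and a $\sigma$-linear map $\varphi$ with $b(\varphi x,\varphi y)=\sigma(b(x,y))$. Then:
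\begin{enumerate}
\item $\disc\cV_s$ does not depend on $s$;
\item there is a continuous character $\pi_1(S)\to\{\pm1\}$ whose pullback along each $s$ is $\varepsilon(\cV_s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ generate $\det\cV$. Write $\varphi(e)=\lambda e$, and let $w$ be the value of the induced form on $(e,e)$. Then $w$ is a unit and $\lambda^2w=\sigma(w)$. As $R[1/p]^\times=p^{\Z}R^\times$, it follows that $\lambda\in R^\times$.

Let $R'$ be the $p$-adically complete lift of the universal pro-finite-\'etale cover of $S$. The map $\sigma$ extends to $R'$, and $(R')^{\sigma=1}=\Z_p$ because $R'/p$ is connected. There is a unit $x\in R'$ with $\lambda\sigma(x)=x$. Indeed, modulo $p$ this is the \'etale equation $\lambda x^{p-1}=1$, and each further approximation is an Artin--Schreier equation; compare \cite[\S4.1]{Katz73}. Then $xe$ is fixed by $\varphi$, and $x^2w$ is fixed by $\sigma$, so $x^2w\in\Q_p^\times$. In particular $x^2\in R[1/p]$, and $\pi_1(S)$ acts on $x$ through a sign character.

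Any $s$ extends to a map $R'/p\to\bar\kappa$, which lifts to a $\sigma$-equivariant map $R'\to W(\bar\kappa)$. The image of $xe$ spans the $\varphi$-fixed line of $\det\cV_s\otimes K(\bar\kappa)$. Hence $\disc\cV_s$ is the class of the constant $x^2w$, and $\varepsilon(\cV_s)$ is pulled back from the sign character just found.
\end{proof}

\begin{corollary}
\label{cor:constant}
Let $S$ be smooth and connected over $\F_p$ or $\Fbar$. Let $\cX\to S$ be a smooth projective family of varieties of dimension $N$, with a relatively ample line bundle $\cL$, and let $n=2m\le N$. Then the Lefschetz form is nondegenerate at every geometric point $s$, and $\delta^n_\ell(\cX_s,\cL_s)$ does not depend on $s$.
\end{corollary}

\begin{proof}
For $\ell\ne p$ this follows from smooth and proper base change, together with hard Lefschetz at a closed point.

Let $\ell=p$. As $S$ is irreducible, we may work on a small affine open and choose $R$ as above. The modules $M^i=H^i_{\cris}(\cX/R)[1/p]$ are finite and carry an integrable connection. So they are projective, and $M^i_s$ is the rational crystalline cohomology of $\cX_s$ (see \cite[\S7]{BO78} and \cite[\S3]{Ogu84}). A horizontal map between such modules has constant rank. By checking at a closed point, we see that $\cL^N$ generates $M^{2N}(N)$. This defines a trace, and the same check shows that the Lefschetz form on $\cV=M^n(m)$ is perfect. Finally, $\Pic R[1/p]$ is a quotient of $\Pic R=\Pic S$, so $\det\cV$ is free if the affine open is small enough. Lemma~\ref{lem:family} now applies.
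\end{proof}

\subsection{Limit Cohomology}

\begin{definition}
A \emph{double point family} of dimension $n=2m\ge2$ is a morphism $f\colon\cY\to\PP^1$ from a variety of dimension $n+1$ over $\Fbar$ such that:
\begin{itemize}
\item the fiber $Z=f^{-1}(1)$ is a variety of dimension $n$;
\item the fiber $Y_0=f^{-1}(0)$ is a reduced union of two varieties $A$ and $B$ of dimension $n$, which meet transversally along a nonempty scheme $D$.
\end{itemize}
\end{definition}

Given such a family, fix an ample class $h$ on $\cY$ and a finite field $\F_q$ over which $f$, $A$, $B$ and $h$ are defined.

\begin{proposition}
\label{prop:limit}
For every $\ell$ there is a graded algebra $\Psi^*$ over the coefficient field of $H_\ell^*$, with a linear automorphism $F$ and, if $\ell=p$, a Frobenius $\varphi$ commuting with $F$. It receives an equivariant algebra homomorphism $\spe\colon H^*_\ell(Y_0)\to\Psi^*$, and the following hold.
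\begin{enumerate}
\item We have $\dim\Psi^i=b_i(Z)$. There is an $F$-invariant trace $\int_\Psi$ on $\Psi^{2n}(n)$ which makes $\Psi^n(m)$ an $\ell$-orthogonal space with the same discriminant as $H^n_\ell(Z)(m)$.
\item If $y$ is a product of $n$ divisor classes on $\cY$, then $\int_\Psi\spe(y|_{Y_0})=\int_Zy|_Z$.
\item There is an $F$-equivariant spectral sequence $E_1^{i,w}\Rightarrow\Psi^{i+w}$, concentrated in the columns $i=-1,0,1$. Its row $w$ is
$$H^{w-2}_\ell(D)(-1)\longrightarrow H^w_\ell(A)\oplus H^w_\ell(B)\longrightarrow H^w_\ell(D),$$
and the components of these maps are, up to sign, the Gysin and restriction maps.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\ell\neq p$, let $\Psi^*$ be the cohomology of the geometric generic fiber over the henselization of $\PP^1_{\F_q}$ at $0$. Let $F$ be a lift of geometric Frobenius and let $\spe$ be the specialization map. Parts (1) and (2) follow from smooth and proper base change. Part (3) is the weight spectral sequence of Rapoport--Zink \cite{RZ82}; see also \cite[\S2]{Sai03}.

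For $\ell=p$, write $W=W(\Fbar)$ and $K=K(\Fbar)$. Let $\Psi^*$ be the log crystalline cohomology of $Y_0$ over the standard log point of $W$, with $p$ inverted. It is the base change of the corresponding cohomology over $W(\F_q)$, and $F$ is the linear extension of the $q$-power Frobenius. Let $\spe$ be \eqref{eq:rigcris} followed by the pullback along the morphism that forgets the log structures. Part (3) is Mokrane's weight spectral sequence \cite{Mok93}, with the corrections in \cite{Nak05}.

To prove (1) and (2), choose an affine open $S=\Spec\Fbar[t,g^{-1}]$ that contains $0$ and $1$ and such that $f$ is smooth over $S\setminus\{0\}$. Let $R$ be the $p$-adic completion of the corresponding localization of $W[t]$, with $\sigma(t)=t^p$. The map $\sigma$ is finite free of rank $p$, and $R[1/p]$ is a principal ideal domain whose residue fields are finite over $K$. If $T$ is a finite torsion $R[1/p]$-module, then $\dim_K\sigma^*T=p\dim_KT$. Therefore
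\begin{equation}
\label{eq:length}
\sigma^*T\cong T\quad\Longrightarrow\quad T=0 .
\end{equation}

The morphism of log schemes $(f^{-1}S,Y_0)\to(S,0)$ is proper, log smooth and of Cartier type. Let $C$ be its log crystalline cohomology relative to $R$, with the log structure given by $t$. By \cite[\S6]{Kato89} and \cite[\S2]{HK94}, the complex $C$ is perfect, its formation commutes with derived base change, and the Frobenius map $\sigma^*C\to C$ becomes an isomorphism after inverting $p$. Put $M^i=H^i(C)[1/p]$, so that $\sigma^*M^i\cong M^i$. Applying \eqref{eq:length} to the torsion submodule shows that every $M^i$ is free. Hence the $\sigma$-equivariant specializations $t\mapsto0$ and $t\mapsto1$ send $M^i$ to $\Psi^i$ and $H^i_p(Z)$. They respect products, Frobenius, and the pullback maps from $H^*_p(\cY)$.

The module $M^{2n}(n)$ has rank one. The image $\tau$ of $h^n$ in it is fixed by $\varphi$ and is nonzero at $t=1$. By \eqref{eq:length}, applied to the quotient by $\tau$, the element $\tau$ is a generator. Define a trace on $M^{2n}(n)$ by $\tau\mapsto\int_Zh^n$, and let $\int_\Psi$ be its specialization at $0$. This trace is $F$-invariant because $h$ is defined over $\F_q$. For $y$ as in (2), the trace of the image of $y$ is fixed by $\sigma$. It is therefore a constant in $\Q_p$, and it has the same value at $0$ as at $1$. This proves (2).

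The cup product gives a Frobenius-equivariant map $M^n(m)\to M^n(m)^\vee$, which is an isomorphism at $t=1$. Its cokernel is torsion, so it vanishes by \eqref{eq:length}. Thus the form on $M^n(m)$ is perfect, and (1) follows from Lemma~\ref{lem:family}.
\end{proof}

\subsection{Review of the Monodromy of Hypersurface Sections}

Let $Y\subset\PP^r$ be a variety over $\F_q$ of odd dimension $n+1\ge3$, with $n=2m$. For a smooth hypersurface section $Z$, the Lefschetz theorems give an orthogonal decomposition of the geometric cohomology
\begin{equation}
\label{eq:vanishing}
H^n_\ell(Z)(m)=H^n_\ell(Y)(m)\perp V_\ell(Z).
\end{equation}
Let $U_d$ be the space of hypersurfaces of degree $d$ that are transverse to $Y$. For $\ell\neq p$, the spaces $V_\ell(Z)$ form an orthogonal lisse sheaf on $U_d$.

\begin{theorem}[{\cite[\S4.4]{Del80}, \cite[\S2.2]{Katz04}}]
\label{thm:monodromy}
Let $\ell\neq p$. For all sufficiently large $d$, the geometric monodromy group of this sheaf is Zariski dense in the full orthogonal group.
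\end{theorem}

There is no restriction on $p$ here. Deligne shows that the group is either finite or Zariski dense, and Katz excludes the finite case for large $d$.

\section{The Discriminant over \texorpdfstring{$\Fbar$}{the Algebraic Closure of a Finite Field}}

All varieties in this section are over $\Fbar$. Call a family of classes $a_\ell\in\Q_\ell^\times/\Q_\ell^{\times2}$, indexed by all primes including $p$, \emph{positive rational} if one number in $\Q_{>0}$ represents every $a_\ell$. These families form a group. We will prove the following two statements.

\begin{theorem}
\label{thm:rational}
Let $X$ be a variety, let $L$ be ample, and let $n$ be even with $0\le n\le\dim X$. Then the family $(\delta^n_\ell(X,L))_\ell$ is positive rational.
\end{theorem}

\begin{theorem}
\label{thm:one}
If $X$ has even dimension, then $\delta_\ell(X)=1$ for every $\ell$.
\end{theorem}

\subsection{\texorpdfstring{$\delta_\ell$}{The Discriminant} is Multiplicative in a Double Point Family}

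\begin{proposition}
\label{prop:additive}
In a double point family we have
$$\chi(Z)\equiv\chi(A)+\chi(B)\pmod4,\qquad \delta_\ell(Z)=\delta_\ell(A)\,\delta_\ell(B).$$
\end{proposition}

\begin{proof}
The spectral sequence of Proposition~\ref{prop:limit} gives $\chi(Z)=\chi(A)+\chi(B)-2\chi(D)$. Since $D$ has odd dimension, $\chi(D)$ is even, and the congruence follows. For the discriminants we identify a subquotient of $\Psi^n(m)$ with a subquotient of
$$U\coloneqq H^n_\ell(A)(m)\perp H^n_\ell(B)(m).$$

\emph{Step 1: the subquotient of $U$.} Define $\rho\colon U\to H^n_\ell(D)(m)$ by $\rho(a,b)=a|_D-b|_D$, and let $J=\ker\rho$. The adjoint of $\rho$ is $\gamma(x)=(i_{A*}x,-i_{B*}x)$, where $i_A$ and $i_B$ are the inclusions of $D$. So $J^\perp$ is the image of $\gamma$. The composite $\rho\gamma$ is multiplication by the class of $N_{D/A}\otimes N_{D/B}=\mathcal O_{\cY}(A+B)|_D$, which is trivial. Hence $J^\perp\subset J$, and Lemma~\ref{lem:linear}(2) gives
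\begin{equation}
\label{eq:U}
\disc U=(-1)^{\dim J^\perp}\disc(J/J^\perp).
\end{equation}

\emph{Step 2: the subquotient of $\Psi^n(m)$.} By the spectral sequence, the eigenvalues of $F$ on $\Psi^n(m)$ are Weil numbers of weights $-1$, $0$ and $1$. Write $\Psi^n(m)=\Psi_{-1}\oplus\Psi_0\oplus\Psi_1$ accordingly. Each summand is the kernel of a polynomial in $F$ with rational coefficients, so it is stable under $\varphi$ when $\ell=p$. As $F$ is an isometry, $\Psi_i$ is orthogonal to $\Psi_j$ unless $i+j=0$. Hence
\begin{equation}
\label{eq:Psi}
\disc\Psi^n(m)=(-1)^{\dim\Psi_{-1}}\disc\Psi_0 .
\end{equation}
Both differentials in row $n$ of the spectral sequence have the same rank as $\rho$. Therefore
\begin{equation}
\label{eq:dim}
\dim\Psi_0\le\dim E_2^{0,n}=\dim U-2\operatorname{rank}\rho=\dim J/J^\perp .
\end{equation}

\emph{Step 3: the traces.} The Mayer--Vietoris sequence for $Y_0=A\cup B$ gives $H^{2n}_\ell(Y_0)=H^{2n}_\ell(A)\oplus H^{2n}_\ell(B)$. Thus $\int_\Psi\circ\spe=c_A\int_A+c_B\int_B$ for two scalars $c_A$ and $c_B$. The class $A\cdot h^{n-1}$ has degree $0$ on $Z$, degree $\int_Dh^{n-1}>0$ on $B$, and degree $-\int_Dh^{n-1}$ on $A$. Proposition~\ref{prop:limit}(2) then gives $c_A=c_B$. Applied to $h^n$, it gives $c_A=c_B=1$.

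\emph{Step 4: the comparison.} The exact sequence
$$H^{n-1}_\ell(D)(m)\to H^n_\ell(Y_0)(m)\to U\xrightarrow{\ \rho\ }H^n_\ell(D)(m)$$
identifies the weight $0$ part of $H^n_\ell(Y_0)(m)$ with $J$. So $\spe$ induces a map $j\colon J\to\Psi_0$, which commutes with $\varphi$ when $\ell=p$. Since $\spe$ is multiplicative, Step~3 shows that $j$ preserves the bilinear forms. Its kernel therefore lies in the radical of $J$, which is $J^\perp$. By \eqref{eq:dim}, the kernel is exactly $J^\perp$ and $j$ is surjective. Thus $J/J^\perp\cong\Psi_0$ as $\ell$-orthogonal spaces.

Comparing dimensions gives
$$\dim J^\perp-\dim\Psi_{-1}=\tfrac12\bigl(b_n(A)+b_n(B)-b_n(Z)\bigr)\eqqcolon r .$$
By \eqref{eq:U}, \eqref{eq:Psi} and Proposition~\ref{prop:limit}(1), we get $\disc H^n_\ell(Z)(m)=(-1)^r\disc U$. Finally, \eqref{eq:beta} and the congruence for $\chi$ show that $\beta(Z)\equiv\beta(A)+\beta(B)+r\pmod2$.
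\end{proof}

\subsection{\texorpdfstring{$\delta_\ell=1$}{The Discriminant is Trivial} for Sections of Even Degree}

\begin{proposition}
\label{prop:even}
Let $Y$ be a variety of odd dimension $n+1$, let $M$ be very ample, and let $Z$ be a smooth member of $|2M|$. Then $b_n(Z)$ is even and $\delta_\ell(Z)=1$ for every $\ell$.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=0$ the scheme $Z$ consists of an even number of points, and the claim is clear.

Let $n\ge2$. By Bertini's theorem we can choose smooth $A,B\in|M|$ such that $A+B+Z$ has simple normal crossings. Then $A$, $B$, $Z$ and $D=A\cap B$ are connected. The scheme $E=D\cap Z$ is a smooth member of $|2M|_D|$ on the variety $D$ of dimension $n-1$. By induction, $\chi(E)$ is even and $\delta_\ell(E)=1$.

We now resolve the pencil spanned by $A+B$ and $Z$. First blow up $Y$ along $A\cap Z$. The strict transforms of $A$ and $Z$ are disjoint copies of $A$ and $Z$. The strict transform of $B$ is its blow-up $B'$ along $E$. If $a,b,z$ are local equations of $A,B,Z$, then the function $ab/z$ becomes $a'b$ in the chart $a=za'$, and it becomes $b/z'$ in the chart $z=az'$. So the remaining base locus is the transverse intersection $B'\cap Z$, which is disjoint from $A$. Blowing it up gives a double point family with smooth fiber $Z$ and singular fiber $A\cup B'$.

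Proposition~\ref{prop:additive} and Lemma~\ref{lem:blowup} give
$$\chi(Z)\equiv\chi(A)+\chi(B)+\chi(E)\pmod 2,\qquad \delta_\ell(Z)=\delta_\ell(A)\,\delta_\ell(B)\,\delta_\ell(E).$$
The smooth members of $|M|$ form one connected family. So $\chi(A)=\chi(B)$, and $\delta_\ell(A)=\delta_\ell(B)$ by Corollary~\ref{cor:constant}. Both claims follow.
\end{proof}

\subsection{The Discriminant of the Vanishing Cohomology}

\begin{lemma}
\label{lem:vanishing}
Let $Y\subset\PP^r$ be a variety of odd dimension $n+1\ge3$ such that $b_n(Y)$ is even. For every sufficiently large even $d$, there is a smooth hypersurface section $Z$ of degree $d$ such that $(\disc V_\ell(Z))_\ell$ is positive rational.
\end{lemma}

\begin{proof}
Descend $Y$ to a finite field and fix a prime $\ell_0\ne p$. By Proposition~\ref{prop:even} and \eqref{eq:vanishing}, the vanishing cohomology has even rank. An orthogonal group of even rank has points with no eigenvalue $\pm1$, for example those with eigenvalues $2$ and $1/2$ in a maximal torus. By Theorem~\ref{thm:monodromy}, some element of $\pi_1(U_d)$ therefore acts on $V_{\ell_0}$ with no eigenvalue $\pm1$. This condition is open and invariant under conjugation. By the Chebotarev density theorem it holds for the Frobenius $F$ at some closed point of $U_d$. Let $Z$ be the corresponding section.

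The characteristic polynomial of $F$ on $V_\ell(Z)$ is the quotient of those on $H^n_\ell(Z)(m)$ and $H^n_\ell(Y)(m)$. So it has rational coefficients and is the same for every $\ell$, including $p$. By Lemma~\ref{lem:linear}(3), every $\disc V_\ell(Z)$ is the class of the one rational number $\det(F-F^{-1})$. The eigenvalues of $F$ have absolute value $1$ and differ from $\pm1$, so they come in non-real pairs $\{\alpha,\bar\alpha\}$. Hence
\[
\det(F-F^{-1})=\prod_{\{\alpha,\bar\alpha\}}|\alpha-\bar\alpha|^2>0 .\qedhere
\]
\end{proof}

\subsection{Proof of the Discriminant Formula}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Write $N=\dim X$ and $n=2m$. If $n=0$, then $\beta_0(X)=0$ and the discriminant is $\int_XL^N>0$. So let $n\ge2$. By Lemma~\ref{lem:linear}(1) we may replace $L$ by a positive multiple, and we take it very ample.

\emph{Case 1: $N=n+1$ and $b_n(X)$ is even.} Take $Z\in|dL|$ as in Lemma~\ref{lem:vanishing}. The cup product of $Z$ restricts on $H^n_\ell(X)(m)$ to $d$ times the Lefschetz form. We have $b_i(Z)=b_i(X)$ for $i<n$, and both $b_n(Z)$ and $b_n(X)$ are even. So $\beta(Z)\equiv\beta_n(X)\pmod 2$, and \eqref{eq:vanishing} gives
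$$\delta_\ell(Z)=\delta^n_\ell(X,L)\cdot\disc V_\ell(Z).$$
The left side is $1$ by Proposition~\ref{prop:even}, and the last factor is positive rational.

\emph{Case 2: $N=n+1$ and $b_n(X)$ is odd.} Let $X'$ be the blow-up of a point, with exceptional divisor $P$. Choose an integer $c>0$ such that $L'=cL-P$ is ample. The space $H^n_\ell(X')(m)$ is the orthogonal sum of $H^n_\ell(X)(m)$, with its form scaled by $c$, and the line spanned by $P^m$. The vector $P^m$ has square $\int P^nL'=-\int P^{n+1}=-1$. Each of $b_2,b_4,\dots,b_n$ increases by one, so $\beta_n(X')=\beta_n(X)+2m-1$. Hence
$$\delta^n_\ell(X',L')=c^{\,b_n(X)}\,\delta^n_\ell(X,L),$$
and Case~1 applies to $X'$.

\emph{Case 3: $N>n+1$.} Let $Y$ be the intersection of $N-n-1$ general members of $|L|$. By weak Lefschetz, restriction to $Y$ is an isomorphism in degrees at most $n$, and it respects the Lefschetz forms. So $\delta^n_\ell(X,L)=\delta^n_\ell(Y,L|_Y)$, and the first two cases apply to $Y$.

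\emph{Case 4: $N=n$.} Let $Y=X\times\PP^1$, let $\xi$ be the class of a fiber of $Y\to\PP^1$, and polarize $Y$ by $L+\xi$. Then
$$H^n_\ell(Y)(m)=H^n_\ell(X)(m)\oplus\xi\cdot H^{n-2}_\ell(X)(m-1),$$
and the Lefschetz form is
$$(x+\xi u,\ y+\xi v)\longmapsto\int_Xxy+\int_XL\,(xv+uy).$$
On the first summand this is the cup product of $X$. The orthogonal complement of that summand consists of the vectors $(\xi-L)u$, and on these the form is $-\int_XL^2uv$. Since $b_i(Y)=b_i(X)+b_{i-2}(X)$, we have
$$\beta_n(Y)=\beta(X)+\beta_{n-2}(X)+b_{n-2}(X).$$
It follows that
$$\delta^n_\ell(Y,L+\xi)=\delta_\ell(X)\cdot\delta^{n-2}_\ell(X,L).$$
The left side and the last factor are positive rational by the cases already treated. Hence so is $(\delta_\ell(X))_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
By Theorem~\ref{thm:rational}, some $\Delta\in\Q_{>0}$ represents every $\delta_\ell(X)$. For each $\ell$, the middle cohomology contains a lattice over $\Z_\ell$, or over $W(\Fbar)$ if $\ell=p$, on which the cup product is perfect. So the Gram determinant of every basis has even $\ell$-adic valuation. Thus $\Delta$ is positive and has even valuation at every prime, which makes it a square in $\Q$.
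\end{proof}

\section{The Discriminant and the Determinant over Perfect Fields}

We return to a variety $X$ of dimension $n=2m$ over an arbitrary perfect field $k$ of characteristic $p$. Let $\Lambda=H^n_{\cris}(X/W(k))/\mathrm{torsion}$, and let $V=\Lambda[1/p](m)$, a $p$-orthogonal space over $k$.

\subsection{Statement of the Main Theorem}

The next result contains Theorem~\ref{thm:ogus} and will imply Theorem~\ref{thm:arf}.

\begin{theorem}
\label{thm:general}
The following hold for every $p$.
\begin{enumerate}
\item We have $\delta_\ell(X_{\bar k})=1$ for every $\ell$. In particular $d_p(X)=(-1)^{\beta(X)}$.
\item The unit $(-1)^{\beta(X)}\det\Lambda$ has a square root $y$ in $W(\bar k)$, and $g(y)=\varepsilon_X(g)\,y$ for all $g\in G_k$.
\end{enumerate}
\end{theorem}

\subsection{Reduction to Finite Fields}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The variety $X$ and an ample line bundle on it descend to a finitely generated $\F_p$-subalgebra of $k$. After localizing this algebra, $X$ is the fiber at a point $s\in S(k)$ of a polarized family of varieties $\cX\to S$, where $S$ is smooth, connected and affine over $\F_p$. By Corollary~\ref{cor:constant}, $\delta_\ell(X_{\bar k})$ equals $\delta_\ell$ of a fiber over $\Fbar$. This is $1$ by Theorem~\ref{thm:one}, which proves (1).

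We next show that $\varepsilon(V)=\varepsilon_X$. Shrink $S$ as in the proof of Corollary~\ref{cor:constant}, so that Lemma~\ref{lem:family} applies to the relative crystalline cohomology $\cV$ in degree $n$. Then $\varepsilon(V)$ is the pullback along $s$ of a sign character of $\pi_1(S)$. The same is true of $\varepsilon_X$, by smooth and proper base change. By the Chebotarev density theorem it suffices to compare the two characters at the closed points of $S$. So suppose that $k=\F_{p^a}$. Let $e$ generate $\det\Lambda$, and choose $x\in K(\bar k)^\times$ such that $xe$ is fixed by $\varphi$. Since $\varphi^a=F$ on $V$, we have
$$xe=\varphi^a(xe)=\sigma^a(x)\det(F\,|\,V)\,e .$$
Thus $\varepsilon(V)$ takes the value $\det(F\,|\,V)=\pm1$ on Frobenius. By \cite{KM74} this is also the determinant of $F$ on $\ell$-adic cohomology, as required.

Now let $k$ be arbitrary again, and choose $e$ and $x$ in the same way. By (1), the element $x^2\det\Lambda$ lies in $(-1)^{\beta(X)}\Q_p^{\times2}$. After multiplying $x$ by an element of $\Q_p^\times$ we may assume that it equals $(-1)^{\beta(X)}$. Then $y=x^{-1}$ is a square root of $(-1)^{\beta(X)}\det\Lambda$, and $G_k$ acts on it through $\varepsilon(V)=\varepsilon_X$.
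\end{proof}

Theorem~\ref{thm:ogus} can also be read as a statement about crystalline Tate classes.

\begin{corollary}
Let $T$ be the $\Q_p$-subspace of $H^n_{\cris}(X_{\bar k}/W(\bar k))[1/p]$ on which the crystalline Frobenius acts by $p^m$. Then the cup product on $T$ has discriminant $(-1)^{\beta(X)+(b_n-\dim T)/2}$.
\end{corollary}

\begin{proof}
Let $I$ be the part of $V\otimes K(\bar k)$ of negative slope. It is totally isotropic, and $I^\perp/I=T\otimes_{\Q_p}K(\bar k)$ by the Dieudonn\'e--Manin classification. Now apply Lemma~\ref{lem:linear}(2) and Theorem~\ref{thm:general}(1).
\end{proof}

\subsection{The Determinant is the Arf Invariant in Characteristic \texorpdfstring{$2$}{2}}

\begin{proof}[Proof of Theorem~\ref{thm:arf}]
Let $y$ be as in Theorem~\ref{thm:general}. The square of its residue lies in $k$. As $k$ is perfect of characteristic $2$, the residue itself lies in $k$. Let $u\in W(k)^\times$ lift this residue, and write $y=u(1+2z)$ with $z\in W(\bar k)$. Then
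$$(-1)^{\beta(X)}\det\Lambda=y^2=u^2(1+4c),\qquad c=z^2+z,$$
and $c\in W(k)$ because $y^2\in W(k)$. This proves (1).

Conversely, let $u$ and $c$ be any elements as in (1). By Hensel's lemma there is $z\in W(\bar k)$ with $z^2+z=c$, and then $y=\pm u(1+2z)$. An element of $G_k$ changes the sign of $y$ exactly when it sends $z$ to $-1-z$. This happens exactly when it interchanges the two roots of $z^2+z=\bar c$ in $\bar k$. So (2) follows from Theorem~\ref{thm:general}(2).

For (3), an even unimodular lattice over $W(k)$ is an orthogonal sum of planes with Gram matrices
$\left(\begin{smallmatrix}2a_i&1\\1&2a_i'\end{smallmatrix}\right)$.
By definition, the Arf invariant of $\frac12\int_Xx^2$ modulo $2$ is the class of $\sum_ia_ia_i'$. In this basis,
$$(-1)^{b_n/2}\det\Lambda=\prod_i(1-4a_ia_i')=1+4c',\qquad c'\equiv\sum_ia_ia_i'\pmod2 .$$
So both $(-1)^{b_n/2}\det\Lambda$ and $(-1)^{\beta(X)}\det\Lambda$ are squares in $W(\bar k)$. Since $-1$ is not a square there, we get $\beta(X)\equiv b_n/2\pmod2$. We may therefore take $c=c'$ in (2). The Artin--Schreier character determines the class of $\bar c$ in $k/\{a^2+a\}$, and (3) follows.
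\end{proof}

Over a finite field this gives the parity of the order of the pole of the zeta function at the center.

\begin{corollary}
Let $X$ be a variety of dimension $n=2m$ over $\F_q$, where $q$ is a power of $2$. The multiplicity of $q^m$ as a root of the characteristic polynomial of Frobenius on $H^n_{\text{\'et}}(X_{\overline{\F}_q},\Q_\ell)$ is congruent to
$$b_n+\operatorname{Tr}_{\F_q/\F_2}\Arf(\Lambda)\pmod 2 .$$
\end{corollary}

\begin{proof}
The eigenvalues other than $\pm q^m$ come in pairs with product $q^n$. So the multiplicities $r_+$ of $q^m$ and $r_-$ of $-q^m$ satisfy $r_++r_-\equiv b_n\pmod2$, and $\varepsilon_X$ takes the value $(-1)^{r_-}$ on Frobenius. By Theorem~\ref{thm:arf}(2), this value is $1$ exactly when $z^2+z=\bar c$ has a root in $\F_q$, that is, when $\bar c$ has trace $0$.
\end{proof}

\end{document}
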